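# Well-quasi-ordered graph classes need not be better-quasi-ordered or of exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the intersection graphs of arcs of a fixed length α < 1/2 on a circle of circumference 1 are always well-quasi-ordered by the induced subgraph relation, and that they are better-quasi-ordered exactly when α is rational. This answers negatively the long-standing question whether every well-quasi-ordered hereditary class of finite structures with finite signature is better-quasi-ordered. We also give a counterexample among posets of width three, the smallest possible width. Finally, we construct well-quasi-ordered hereditary graph classes whose number of unlabelled $n$-vertex members eventually exceeds any prescribed function $n^{o(n)}$. These results settle two of the five central problems on hereditary classes listed by Pouzet and Zaguia.

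## 1. Introduction

Finite structures are considered up to isomorphism and ordered by embeddability, written $\le$. For graphs this is the induced subgraph relation. A class is *hereditary* if it is closed downwards. The *age* of a structure is the class of its finite substructures. The *profile* $\varphi_{\mathcal C}(n)$ of a class $\mathcal C$ is the number of its $n$-element members.

A quasi-order is a *well-quasi-order* (wqo) if every infinite sequence $x_1,x_2,\dots$ has $x_i\le x_j$ for some $i<j$. Rado [13] constructed a wqo whose downward closed subsets contain an infinite antichain. Nash-Williams [8] introduced the stronger notion of *better-quasi-order* (bqo), which excludes such behaviour, and suggested that most naturally occurring wqos are bqos.

Pouzet and Zaguia [12] single out five central problems on wqo hereditary classes, from a line of questions going back to the 1970s. Two of them are the following.

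**Problem A** ([12, Problem 2]; also [9]). Is every wqo hereditary class of finite structures with finite signature bqo?

**Problem B** ([12, Problem 5]). Is the profile of every wqo hereditary class with bounded signature at most exponential?

### Previous results

Both problems were open for graphs. The known counterexamples, based on work of Pouzet and Sobrani, use infinitely many relations of unbounded arity (see [12]).

Problem A has a positive answer for the minimal prime graph classes classified by Oudrar, Pouzet and Zaguia [9]. Pouzet and Zaguia [12] proved a positive answer for posets of width at most two, bipartite permutation graphs and 321-avoiding permutations.

For Problem B, Duron, Mählmann and Toruńczyk [3] proved that a hereditary graph class which stays wqo when vertices carry two labels has bounded clique-width, and hence at most exponential profile. With work of Dumas and Lopez [2], this also settled Pouzet's conjecture on labelled wqo for graphs. Without labels, Lozin, Razgon and Zamaraev [7] had shown that wqo does not imply bounded clique-width.

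### New results

For $0<\alpha<1/2$, let $\mathcal A_\alpha$ be the class of intersection graphs of finite sets of open arcs of length $\alpha$ on a circle of circumference 1.

**Theorem 1.** *The hereditary class $\mathcal A_\alpha$ is wqo for every $\alpha$. It is bqo if and only if $\alpha$ is rational.*

*For irrational $\alpha$, it contains infinitely many ages that are pairwise incomparable under inclusion, although each of its proper hereditary subclasses is bqo. Distinct irrational values of $\alpha$ give incomparable classes.*

Thus there are continuum many minimal counterexamples to Problem A. The next theorem shows that the positive results of [12] are sharp.

**Theorem 2.** *There are hereditary classes that are wqo but not bqo among each of the following:*

- *the 4321-avoiding permutations;*
- *the posets of width at most three and dimension at most two;*
- *the $K_4$-free permutation graphs.*

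Problem B also has a negative answer.

**Theorem 3.** *Let $f:\mathbb N\to[1,\infty)$ satisfy $\log f(n)=o(n\log n)$. There is a wqo hereditary class $\mathcal C$ of graphs with $\varphi_{\mathcal C}(n)\ge f(n)$ for all sufficiently large $n$.*

Every graph class of bounded twin-width has profile $2^{O(n)}$ [1]. Taking $f(n)=(\log n)^n$ for large $n$ therefore gives the following strengthening of the theorem of [7].

**Corollary 4.** *There is a wqo hereditary graph class of unbounded twin-width.*

### Method

A finite set of arcs is either spread densely around the circle or leaves a gap. In the first case its graph contains every small member of $\mathcal A_\alpha$. In the second case the gap cuts the orbits of the irrational rotation into pieces of bounded length, and the graph can be encoded by a word over a fixed alphabet. This proves wqo.

A finite graph can also force two of its arcs to lie at a nearly prescribed distance in every representation. Replacing these two arcs by infinitely many near copies records that distance in an age. Different distances then give incomparable ages.

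The dichotomy in the first step follows the pattern of [7] and of the use of uniformly recurrent words in [9]. The word encoding follows the idea of letter graphs [11]. The distance estimate adapts Poincaré's rotation number argument. Theorem 3 modifies the construction of [7].

## 2. Standard facts

Write $Q^*$ for the finite words over a quasi-order $Q$, with the subword order. We use only the following facts; see [10] for an introduction.

**(F1)** Finite products of wqos are wqo. If $Q$ is wqo, so is $Q^*$ (Higman [4]). If $\Sigma$ is finite, then $\Sigma^*$ is bqo (Nash-Williams [8]).

**(F2)** Every bqo is wqo, and a union of finitely many bqo subsets of a quasi-order is bqo. Suppose $c:P\to Q$ satisfies $c(x)\le c(y)\Rightarrow x\le y$. If $Q$ is wqo, or bqo, then so is $P$.

**(F3)** A bqo contains no family $(x_{n,m})_{1\le n<m}$ with $x_{n,m}\not\le x_{m,l}$ for all $n<m<l$. This is the definition of bqo applied to the barrier of pairs.

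**(F4)** If $\{y:x\not\le y\}$ is wqo for every $x\in Q$, then $Q$ is wqo. To see this, take $x$ to be the first term of a given sequence.

## 3. Two classes defined by a rotation

Identify the circle $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$, and write $\|x-y\|$ for circular distance. Until Section 5.2, fix an irrational $\alpha\in(0,1/2)$ and put
$$Rx=x+\alpha \pmod 1.$$

Call a family of points of $[0,1)$ *generic* if its members and $0$ lie in pairwise different $R$-orbits. Orbits are countable, so a countable generic family can be extended by a point in any given open interval. We keep families generic in this way without further comment.

### 3.1. The arc model

A *configuration* is a finite generic set $S\subset[0,1)$. The *position* of a point is the point itself. The graph $G(S)$ joins distinct $x,y\in S$ when $\|x-y\|<\alpha$, that is, when the arcs $(x,x+\alpha)$ and $(y,y+\alpha)$ meet.

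Every member of $\mathcal A_\alpha$ has the form $G(S)$. Indeed, take any representation. The pairs at distance exactly $\alpha$ form disjoint paths $x,Rx,\dots,R^kx$, since $R$ has no periodic points. On each such path, move $R^jx$ forward by $j\varepsilon$. For small $\varepsilon>0$ this preserves the graph and leaves no pair at distance exactly $\alpha$. A further small perturbation makes the set generic.

### 3.2. The permutation model

Consider three increasing segments in the unit square:
$$
\begin{aligned}
A&=\{(x,x+\alpha):0<x<1-\alpha\},\\
B&=\{(x,x):0<x<1\},\\
C&=\{(x,x+\alpha-1):1-\alpha<x<1\}.
\end{aligned}
$$
There are two *kinds* of points: the *diagonal* points, in $B$, and the *off-diagonal* points $(x,Rx)$, in $A\cup C$. The *position* of a point is its first coordinate. A *configuration* is a finite set $S\subset A\cup B\cup C$ whose family of positions is generic.

A configuration determines three structures:

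- a permutation, given by the two coordinate orders;
- a poset, given by the intersection of these orders;
- the incomparability graph $G(S)$ of this poset, in which $(x,y)$ and $(x',y')$ are adjacent when $(x-x')(y-y')<0$.

As $S$ varies, we get three hereditary classes. Since $A$, $B$ and $C$ are chains, these classes lie in the three families of Theorem 2.

### 3.3. Both models are wqo

In the arc model, write $S\preceq S'$ if $G(S)\le G(S')$, and regard all points as being of one kind. In the permutation model, write $S\preceq S'$ if some injection $S\to S'$ preserves both coordinate orders. Such an injection also embeds the poset and the graph.

Genericity gives the following in both models.

**Stability.** For each configuration $S$ there is $\eta(S)>0$ with this property: if every position is changed by less than $\eta(S)$ and kinds are kept, then the points remain distinct and the graph is unchanged. In the permutation model, both coordinate orders are unchanged as well.

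The next lemma is the usual Kakutani–Rokhlin tower over an interval.

**Lemma 5.** *Let $J=[a,b)\subseteq[0,1)$ be nonempty. There are a map $t:[0,1)\to J$ and a partition of $[0,1)$ into finitely many intervals, called cells, such that:*

1. *$t(x)$ lies in the orbit of $x$;*
2. *$t$ is strictly increasing on each cell;*
3. *$t(Rx)=t(x)$ whenever $x\notin J$.*

*Proof.* Let $n(x)$ be the least $n\ge0$ with $R^nx\in J$, and put $t(x)=R^{n(x)}x$. The positive multiples of $\alpha$ are dense in $\mathbb T$, so $n(x)$ exists and is bounded by some $N$. Properties 1 and 3 are immediate.

Cut $[0,1)$ into left-closed, right-open intervals at the points $R^{-n}e$, where $0\le n\le N$ and $e\in\{0,a,b\}$ is taken modulo 1. On each resulting cell, every $R^n$ with $n\le N$ is a translation whose image is contained in $J$ or disjoint from $J$. Hence $n(x)$ is constant on the cell, and $t$ is a translation there. ∎

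By property 2, the order of two numbers $x,y$ is determined by their cells together with the order of $t(x),t(y)$.

**Proposition 6.** *In either model, for every configuration $S$, the set $\{S':S\not\preceq S'\}$ is bqo.*

*Proof.* Partition $[0,1)$ into finitely many intervals $[a,b)$ of length less than $\eta(S)$. If each of them contains the position of a point of $S'$ of each kind, then $S\preceq S'$ by stability. By (F2), it therefore suffices to fix one such interval $J$ and one kind, and to treat the configurations having no point of that kind with position in $J$.

Take $t$ from Lemma 5. We assign to every point a real *height*, lying in the orbit of its position, and a *letter* from a fixed finite alphabet.

*Arc model.* Give $x$ the height $t(x)=t(Rx)$. Its letter is the pair of cells containing $x$ and $Rx$. These cells are different, because $t$ is injective on each cell. For distinct points $x,y$, their letters and the order of their heights determine the linear order of $x,Rx,y,Ry$. This determines whether their arcs meet.

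*Permutation model.* If the missing kind is off-diagonal, put $t_1=t_2=t$. If it is diagonal, put $t_1=t\circ R$ and $t_2=t$. In both cases, property 3 gives
$$t_1(x)=t_2(y)\quad\text{for every point }(x,y)\text{ of the configuration}.$$
Take this common value as the height.

Each $t_i$ is strictly increasing on the cells of a finite interval partition $\mathcal P_i$. The letter of $(x,y)$ records the $\mathcal P_1$-cell of $x$ and the $\mathcal P_2$-cell of $y$. The letters of two points and the order of their heights then determine their order in both coordinates.

In either model, distinct points have distinct heights by genericity. List the letters of $S'$ by increasing height to obtain a word $w(S')$. If $w(S')$ is a subword of $w(S'')$, the corresponding injection preserves letters and the order of heights, so $S'\preceq S''$. Now apply (F1) and (F2). ∎

**Corollary 7.** *The class $\mathcal A_\alpha$ and the three classes of Section 3.2 are wqo. Every proper hereditary subclass of any of them is bqo.*

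*Proof.* Configurations are wqo by Proposition 6 and (F4), so the four classes are wqo by (F2). A proper hereditary subclass omits the structure of some configuration $S$. All its members are then represented by configurations $S'$ with $S\not\preceq S'$, so it is bqo. ∎

## 4. Finite graphs determine distances

**Lemma 8.** *Let $\gamma\in(0,1)$ be irrational and let $\varepsilon>0$. The following holds for all sufficiently large $q$.*

*Let $2\le s\le q-2$, and let $g:\mathbb Z/q\mathbb Z\to\mathbb T$ be injective. Suppose that for every $i$ there is an open arc $K_i$ of length $\gamma$ with*
$$g^{-1}(K_i)=\{i+1,\dots,i+s\}.$$
*Then $|q\gamma-s|\le1$, and for every $j$,*
$$\Bigl|\,\|g(j)-g(0)\|-\|j/q\|\,\Bigr|<\varepsilon .$$

*Proof.* The difference of two distinct open arcs of equal length is connected. The set $K_i\setminus K_{i+2}$ contains $g(i+1)$ and $g(i+2)$, and no other point of the image of $g$. These two points are therefore neighbours in the cyclic order of the image.

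This holds for every $i$, so $g$ preserves or reverses cyclic order. After applying an isometry of the circle, we may lift $g$ to a strictly increasing map $F:\mathbb Z\to\mathbb R$ with $F(0)=0$ and $F(i+q)=F(i)+1$.

The arc $K_i$ lifts to an interval of length $\gamma$ that contains $F(i+1),\dots,F(i+s)$ but neither $F(i)$ nor $F(i+s+1)$. It follows that, for every $i$,
$$F(i+s-1)-F(i)\le\gamma\le F(i+s+1)-F(i).$$
Iterating gives
$$F\bigl(n(s-1)\bigr)\le n\gamma\le F\bigl(n(s+1)\bigr)\qquad(n\ge1).\tag{1}$$
Taking $n=q$ yields $s-1\le q\gamma\le s+1$. In particular, both $(s-1)/q$ and $(s+1)/q$ are within $2/q$ of $\gamma$.

Since $\gamma$ is irrational, there is $N=N(\gamma,\varepsilon)$ such that every open real interval of length $\varepsilon/2$ contains a number $n\gamma-m$ with $1\le n\le N$ and $m\in\mathbb Z$. Assume $q\ge4N/\varepsilon$.

Given $j$, choose such a number in $(j/q+\varepsilon/2,\ j/q+\varepsilon)$. Then
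$$\frac{n(s-1)-mq}{q}\ge n\gamma-m-\frac{2N}{q}>\frac jq .$$
By monotonicity and (1),
$$F(j)<F\bigl(n(s-1)-mq\bigr)\le n\gamma-m<j/q+\varepsilon.$$

Choosing instead $n\gamma-m\in(j/q-\varepsilon,\ j/q-\varepsilon/2)$ gives $n(s+1)-mq<j$, and hence $F(j)>n\gamma-m>j/q-\varepsilon$. Thus $|F(j)-j/q|<\varepsilon$, which proves the lemma. ∎

For points $u,v$ of a configuration, let $d(u,v)$ be the circular distance between their positions.

**Lemma 9.** *In either model, for every $n\ge1$, there are a configuration $S_n$ and points $u_n,v_n\in S_n$ with $d(u_n,v_n)=4^{-n}$ such that, for every configuration $S'$ and every graph embedding $f:G(S_n)\to G(S')$,*
$$d\bigl(f(u_n),f(v_n)\bigr)>\tfrac12\,4^{-n}.$$

*Proof.* Put $\varepsilon=\frac12 4^{-n}$. Take a large multiple $q$ of $4^n$, so that Lemma 8 applies for each $\gamma\in\{2\alpha,\alpha,1-\alpha\}$. Put $p=\lfloor q\alpha\rfloor$. We may assume $p\ge1$ and $2p+1\le q-2$.

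Choose points $b_j$, for $j\in\mathbb Z/q\mathbb Z$, with positions $\theta+j/q$ modulo 1. Since $\alpha$ is irrational, $\theta$ can be chosen to make these positions generic. In the permutation model, take these points on the diagonal. Set $u_n=b_0$ and $v_n=b_{q/4^n}$.

It suffices to construct $S_n\supseteq\{b_j\}$ so that, for every embedding $f$, the map sending $j$ to the position of $f(b_j)$ satisfies the hypothesis of Lemma 8.

*Arc model.* Let $S_n$ consist of the points $b_j$. The closed neighbourhood of $b_j$ is $\{b_{j-p},\dots,b_{j+p}\}$. So the open arc of length $2\alpha$ centred at $f(b_j)$ contains the images of exactly these points. Lemma 8 applies with $\gamma=2\alpha$ and $s=2p+1$.

*Permutation model.* We first describe adjacency. Each of $A,B,C$ is independent, and every point of $A$ is adjacent to every point of $C$.

For an off-diagonal point $z=(x,Rx)$, let $I(z)$ be the open real interval between its coordinates. A diagonal point is adjacent to $z$ exactly when its position lies in $I(z)$. Let $K(z)$ be the arc $(x,x+\alpha)$, and let $K'(z)$ be the complementary open arc, of length $1-\alpha$. Then
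$$I(z)=K(z)\ \text{ for }z\in A,\qquad I(z)=K'(z)\ \text{ for }z\in C.\tag{2}$$
We identify diagonal points with their positions. Within a configuration they are never endpoints of these arcs.

Starting from the points $b_j$, build $S_n$ in three steps.

1. For each $i$, add an off-diagonal point $z_i$ with position slightly before $b_{i+1}$. Among the $b_j$, the arc $K(z_i)$ then contains exactly $b_{i+1},\dots,b_{i+p+1}$.
2. Choose $\delta>0$ so that $I_0=(\delta,1-\delta)$ contains all coordinates used so far. Add finitely many points $z\in A$, with $I(z)$ meeting $I_0$, whose intervals cover $I_0$. Do the same with points of $C$. This is possible by compactness of $[\delta,1-\delta]$.
3. For every two off-diagonal points $z,z'$ with $I(z)\cap I(z')\cap I_0\neq\varnothing$, add a diagonal point in this intersection.

Let $f:G(S_n)\to G(S')$ be an embedding. Colour each vertex according to which of $A,B,C$ contains its image. This is a proper 3-colouring.

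Every diagonal vertex lies in $I_0$, so it has neighbours in both $A$ and $C$. Suppose $z,z'\in S_n\cap A$ have a common diagonal neighbour $b$, and choose a neighbour $c\in S_n\cap C$ of $b$. Both $zbc$ and $z'bc$ are triangles, so $z$ and $z'$ have the same colour.

The nonempty open sets $I(z)\cap I_0$, for $z\in S_n\cap A$, cover the connected set $I_0$. By step 3, it follows that all of $S_n\cap A$ has one colour. Likewise $S_n\cap C$ has a second colour, and so $S_n\cap B$ has the third.

The two parts mapped into $A$ and $C$ must be completely adjacent to each other. No off-diagonal point is adjacent to all the $b_j$, because $1/q<\alpha<1-\alpha$. Hence $f$ maps $S_n\cap B$ into $B$, and it either preserves or exchanges $A$ and $C$.

If $f$ preserves them, (2) gives
$$b_j\in K(z_i)\iff f(b_j)\in K(f(z_i)).$$
If $f$ exchanges them, the same holds with $K'(f(z_i))$ on the right. So Lemma 8 applies with $s=p+1$ and with $\gamma=\alpha$ or $\gamma=1-\alpha$. ∎

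## 5. Proofs of Theorems 1 and 2

### 5.1. Failure of better-quasi-ordering

Work in either model, and take $S_n,u_n,v_n$ from Lemma 9. Choose disjoint countably infinite sets $U_n,V_n$ of new points, of the same kind as $u_n$ and $v_n$. Their positions should differ from those of $u_n$ and $v_n$, respectively, by less than
$$\min\{\eta(S_n),\ \tfrac12 4^{-n}\}.$$
Make these choices so that $X_n=S_n\cup U_n\cup V_n$ is generic. Then:

- **(a)** replacing $u_n$ by any $u\in U_n$ and $v_n$ by any $v\in V_n$ does not change $G(S_n)$;
- **(b)** any two points of $U_n\cup V_n$ are at distance at most $2\cdot4^{-n}$.

For $n<m$, let $T_{n,m}$ consist of $S_n$ together with $|S_m|+1$ points from each of $U_n$ and $V_n$.

**Claim.** *If $n<m$, then $G(T_{n,m})$ does not embed in $G(S')$ for any finite $S'\subset X_m$.*

Suppose $f$ is such an embedding. Since $f$ is injective, some $u\in U_n\cap T_{n,m}$ and some $v\in V_n\cap T_{n,m}$ are mapped outside $S_m$. Their images lie in $U_m\cup V_m$, so (b) gives
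$$d(f(u),f(v))\le2\cdot4^{-m}\le\tfrac12 4^{-n}.$$
By (a), there is a copy of $G(S_n)$ in $G(T_{n,m})$ in which $u,v$ play the roles of $u_n,v_n$. The restriction of $f$ to this copy contradicts Lemma 9. This proves the claim.

In particular,
$$G(T_{n,m})\not\le G(T_{m,l})\qquad\text{for all }n<m<l.$$
By (F3), neither graph class is bqo. An embedding of permutations or posets induces an embedding of their graphs, so the permutation class and the poset class are not bqo either. Together with Corollary 7, this proves **Theorem 2**.

Now let $\mathcal I_n$ be the age consisting of the graphs $G(S')$ with $S'\subset X_n$ finite. The claim gives $\mathcal I_n\not\subseteq\mathcal I_m$ for $n<m$. The downward closed subsets of a wqo have no infinite strictly descending chain. By Ramsey's theorem, infinitely many of the $\mathcal I_n$ are therefore pairwise incomparable.

### 5.2. The remaining assertions of Theorem 1

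Suppose $\mathcal A_\alpha\subseteq\mathcal A_\beta$, where $\alpha,\beta\in(0,1/2)$ are irrational. The graph of $q$ equally spaced arcs of length $\alpha$ then has a representation by arcs of length $\beta$. For large $q$, apply Lemma 8 to its closed neighbourhoods, with $\gamma=2\beta$ and $s=2\lfloor q\alpha\rfloor+1$. We obtain
$$\bigl|2q\beta-2\lfloor q\alpha\rfloor-1\bigr|\le1.$$
Dividing by $q$ and letting $q\to\infty$ gives $\alpha=\beta$.

Finally, let $\alpha=p/q$ be rational. Write each point of $[0,1)$ uniquely as $(i+t)/q$, with $i\in\{0,\dots,q-1\}$ and $t\in[0,1)$. Whether $(i+t)/q$ and $(i'+t')/q$ are at distance less than $p/q$ depends only on $i$, $i'$ and the sign of $t-t'$.

Encode a finite set of points by listing its values of $t$ in increasing order and recording, for each value, the set of indices $i$ occurring with it. This is a word over a finite alphabet, and a subword embedding gives a graph embedding. By (F1) and (F2), $\mathcal A_\alpha$ is bqo, and hence wqo. This completes the proof of **Theorem 1**. ∎

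## 6. Superexponential profiles

For each $k\ge0$, let $w_k(0),w_k(1),\dots$ be a periodic sequence of positive integers. Give the positive integer $i=2^k(2s+1)$ the *level* $k$ and the *colour*
$$c(i)=(k,w_k(s)).$$
Let $D$ be the graph on the positive integers in which distinct $i,j$ are adjacent when
$$|i-j|=1\quad\text{or}\quad c(i)=c(j).$$
Let $\mathcal C$ be the age of $D$. When all the $w_k$ are constant, this is the class of [7]. We show that wqo survives every choice of periodic sequences, while suitable choices make the profile large.

A *run* of a finite set of integers is a maximal subset of consecutive integers.

**Lemma 10.** *For every choice of periodic sequences $w_k$, the class $\mathcal C$ is wqo.*

*Proof.* Fix $X\subseteq\{1,\dots,N\}$. By (F4), it suffices to show that the finite graphs $D[Y]$ with $D[X]\not\le D[Y]$ are wqo.

Let $P$ be $2^N$ times the product of the periods of $w_0,\dots,w_{N-1}$. An integer $i=2^k(2s+1)\le N$ has $k<N$. Adding $P$ to it preserves its level and increases $s$ by a multiple of the period of $w_k$. Hence
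$$c(i+hP)=c(i)\qquad(1\le i\le N,\ h\ge0).$$
Any $P+N$ consecutive positive integers therefore contain a copy of $D[X]$. So every run of $Y$ has fewer than $P+N$ elements.

Choose $K$ with $2^K\ge P+N$. Call a colour *low* if its level is less than $K$, and *high* otherwise. There are finitely many low colours. Vertices of high colour are multiples of $2^K$, so each run of $Y$ contains at most one of them.

The *type* of a run is its sequence of colours, with the high colour, if there is one, replaced by $*$. The set $\Theta$ of possible types is finite. Let $v_0\in\mathbb N_0^\Theta$ count by type the runs of $Y$ that have no high colour. For each high colour $h$ occurring in $Y$, let $v_h\in\mathbb N_0^\Theta$ count by type the runs containing $h$. Encode $Y$ by $v_0$ and a list of the vectors $v_h$ in any order. This code belongs to
$$\mathbb N_0^\Theta\times(\mathbb N_0^\Theta)^*,$$
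which is wqo by (F1).

Suppose the code of $Y$ is at most the code of $Y'$. Then there is an injection $\sigma$ from the high colours of $Y$ to those of $Y'$, and a type-preserving injection of runs that sends runs containing $h$ to runs containing $\sigma(h)$. Translate each run onto its image.

Under the resulting injection, two vertices are consecutive exactly when their images are, and they have equal colours exactly when their images do. So $D[Y]\le D[Y']$, and (F2) finishes the proof. ∎

Call a periodic sequence *$M$-rich* if every word of length $2M$ over $\{1,\dots,2M\}$ occurs in it as a block of consecutive terms. Such a sequence is obtained by concatenating all these words and repeating the result.

**Lemma 11.** *Suppose $w_k$ is $M$-rich, and put $L=2^{k+1}+1$. If $2L\le n\le M$ and $r=\lfloor n/(2L)\rfloor$, then*
$$\varphi_{\mathcal C}(n)\ \ge\ \psi_k(n):=\frac{r^r}{4^r(L+1)^n}.$$

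*Proof.* Let $E$ be an equivalence relation on $\{1,\dots,4r\}$. Since $4r\le2M$, there is $s\ge0$ such that
$$w_k(s+a)=w_k(s+b)\iff a\mathrel E b\qquad(1\le a,b\le4r).$$
Put $e_a=2^k(2(s+a)+1)$, and let $Y$ be the union of the $2r$ integer intervals $[e_{2j-1},e_{2j}]$. These intervals are the runs of $Y$, and each has $L$ elements.

Label the vertices of each run $0,1,\dots,L-1$ from left to right. Add any $n-2rL$ further vertices of $D$ and give them one additional label. We obtain a labelled $n$-vertex member of $\mathcal C$.

We claim that $E$ can be recovered from this labelled graph together with the left-to-right order of its $2r$ vertices labelled $0$.

All the $e_a$ have the same parity. So a vertex labelled $\ell$ and a vertex labelled $\ell+1$ have different parities, and hence different colours. They are adjacent exactly when they lie in the same run. Starting at $e_{2j-1}$, we can therefore follow the labels to identify $e_{2j}$. For $a\ne b$, the integers $e_a,e_b$ are not consecutive, so they are adjacent exactly when $a\mathrel E b$. This proves the claim.

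An $n$-vertex graph has at most $(L+1)^n$ labellings, and there are $(2r)!\le4^rr^{2r}$ ways to order the vertices labelled $0$. On the other hand, there are at least $r^{3r}$ choices of $E$: put the first $r$ elements in different classes and assign the remaining $3r$ freely to these classes. Thus
$$\varphi_{\mathcal C}(n)\,(L+1)^n\,4^rr^{2r}\ge r^{3r}.\qquad∎$$

**Proof of Theorem 3.** The function $\psi_k$ does not depend on the chosen sequences. For fixed $k$,
$$\lim_{n\to\infty}\frac{\log\psi_k(n)}{n\log n}=\frac1{2(2^{k+1}+1)}>0.$$
Since $\log f(n)=o(n\log n)$, we can choose integers $N_0<N_1<\cdots$ such that $N_k\ge2(2^{k+1}+1)$ and $\psi_k(n)\ge f(n)$ for all $n\ge N_k$.

Let each $w_k$ be $N_{k+1}$-rich. The class $\mathcal C$ is wqo by Lemma 10. Every $n\ge N_0$ satisfies $N_k\le n\le N_{k+1}$ for some $k$, and Lemma 11 then gives
$$\varphi_{\mathcal C}(n)\ge\psi_k(n)\ge f(n).\qquad∎$$

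## 7. Remarks

A wqo containing a family as in (F3) contains a copy of Rado's order [13, 6]. So for irrational $\alpha$, Rado's order occurs inside the wqo class $\mathcal A_\alpha$. The countable graphs on the sets $X_n$ also contain an infinite antichain, although all their finite induced subgraphs lie in this one wqo class. This contrasts with Laver's theorem [5] that countable linear orders are bqo.

The graphs $G(S_n)$, with the constants $u_n,v_n$, form a sequence with no increasing pair. The classes of Theorems 1 and 2 therefore agree with the conjecture of [9, 12] that two constants always witness a failure of labelled wqo. We do not settle that conjecture. We also leave open whether Theorem 3 is optimal, that is, whether every wqo hereditary graph class has profile $n^{o(n)}$.

## References

1. É. Bonnet, J. Nešetřil, P. Ossona de Mendez, S. Siebertz and S. Thomassé, *Twin-width and permutations*, Log. Methods Comput. Sci. 20 (2024).
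2. M. Dumas and A. Lopez, *Well-quasi-ordered classes of bounded clique-width*, LICS 2026; arXiv:2601.18571.
3. J. Duron, N. Mählmann and S. Toruńczyk, *Hereditary 2-WQO graph classes have bounded clique-width*, arXiv:2607.10939.
4. G. Higman, *Ordering by divisibility in abstract algebras*, Proc. London Math. Soc. (3) 2 (1952), 326–336.
5. R. Laver, *On Fraïssé's order type conjecture*, Ann. of Math. 93 (1971), 89–111.
6. R. Laver, *Well-quasi-orderings and sets of finite sequences*, Math. Proc. Cambridge Philos. Soc. 79 (1976), 1–10.
7. V. Lozin, I. Razgon and V. Zamaraev, *Well-quasi-ordering versus clique-width*, J. Combin. Theory Ser. B 130 (2018), 1–18; see also arXiv:1503.00571.
8. C. St. J. A. Nash-Williams, *On well-quasi-ordering infinite trees*, Proc. Cambridge Philos. Soc. 61 (1965), 697–720; *On better-quasi-ordering transfinite sequences*, ibid. 64 (1968), 273–290.
9. D. Oudrar, M. Pouzet and I. Zaguia, *Minimal prime ages, words and permutation graphs*, arXiv:2206.01557; extended abstract, arXiv:2205.08992.
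10. Y. Pequignot, *Towards better: a motivated introduction to better-quasi-orders*, EMS Surv. Math. Sci. 4 (2017), 185–218.
11. M. Petkovšek, *Letter graphs and well-quasi-order by induced subgraphs*, Discrete Math. 244 (2002), 375–388.
12. M. Pouzet and I. Zaguia, *Hereditary classes of ordered sets of width at most two*, European J. Combin. (2024), 103813; arXiv:2112.02633.
13. R. Rado, *Partial well-ordering of sets of vectors*, Mathematika 1 (1954), 89–95.
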